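\documentclass[12pt]{amsart}
\usepackage{amssymb,geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathcal A}
\newcommand{\V}{\mathcal V}
\newcommand{\SG}{\mathfrak S_\Omega}
\newcommand{\bA}{\mathbf A}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{The Dry Ten Martini Problem beyond Sturmian systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study which gap labels are attained by Schr\"odinger operators over the Tribonacci subshift, and over almost every Arnoux--Rauzy subshift. We prove that a gap is closed exactly when the transfer matrices across the tiles of the subshift converge to $\pm I$. It follows that all gaps are open at every nonzero coupling for an explicit family of potentials. All gaps are also open at all but countably many couplings for every nonconstant function of the letter, and for metric combs with generic tooth lengths.

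We then show that such results fail for generic codings of circle rotations and for a large class of non-Pisot substitutions. For these systems, infinitely many labels allowed by the gap labelling theorem are missed by every potential of a given finite range.
\end{abstract}

\maketitle

\section{Introduction}

A gap labelling theorem (GLT) associates to a dynamical system a countable group, which contains the value of the integrated density of states (IDS) in every spectral gap \cite{BBG92,DF}. This paper concerns the converse, for operators determined by a local rule:

\emph{Once the underlying subshift is no longer Sturmian, are all the allowed labels still attained? If not, what closes the gaps?}

\subsection*{The classical setting: one frequency}

The question of whether all allowed gaps are open is the Dry Ten Martini Problem (DTMP). For the non-critical almost Mathieu operator it was solved by Avila, You and Zhou \cite{AYZ}; see \cite{Ge,LXZ} for recent extensions to other analytic one-frequency potentials. Among subshifts, it was solved for period doubling by Bellissard, Bovier and Ghez \cite{BBG91}. For Sturmian Hamiltonians, Raymond \cite{Ray} treated large coupling, Damanik, Gorodetski and Yessen \cite{DGY} treated the Fibonacci case, and Band, Beckus and Loewy \cite{BBL} gave the full solution.

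Sofer \cite{So} extended the method of \cite{BBL} to decorated graphs, building on the GLT of \cite{BS}. He determined the labels attained by discrete Sturmian combs, and conjectured that Sturmian metric graphs with generic edge lengths attain all labels.

These Sturmian results rest on the trace map of a pair of matrices, or on the tree of spectral bands which it produces.

\subsection*{From one frequency to two}

The three-letter counterparts of Sturmian subshifts are the Arnoux--Rauzy subshifts \cite{AR}. The basic example is the Tribonacci subshift, which codes a rotation of the two-dimensional torus \cite{Ra} and has a label group of rank three. Its spectrum is a Cantor set of measure zero \cite{DL}. To our knowledge, neither a tree of bands nor hyperbolicity of the trace map is available for it, and its DTMP has remained open. The results we know with several frequencies concern small analytic potentials \cite{PS}, or generic continuous potentials \cite{ABD}, and say nothing about a fixed local rule.

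We use the order on the projective line in place of traces. At a closed gap, the lifted actions of the transfer matrices define a nested sequence of intervals. We show that these intervals shrink, and that the transfer matrices therefore tend to $\pm I$. This is an aperiodic form of the classical criterion that a periodic operator has a closed gap exactly where its monodromy matrix is $\pm I$.

Two ingredients have precedents. A strict inequality at one point of the projective line locks the rotation number from one side, as in the theory of forced circle maps \cite{BJ}. For translations, our nested intervals reduce to the non-expanding seminorm used for Arnoux--Rauzy matrices in \cite{AD,DHS}.

The results can be grouped under two headings.
\begin{itemize}
\item For typical Arnoux--Rauzy subshifts, closed gaps are rigid. They are excluded by a conserved quantity, or else removed by varying a parameter.
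\item For other subshifts of equally low complexity, the dynamics itself closes infinitely many gaps, whatever values the potential takes.
\end{itemize}

Section~\ref{s:main} presents the models and results, and Section~\ref{s:pre} collects the tools. Section~\ref{s:closed} proves the criterion for closed gaps, and Section~\ref{s:generic} studies its dependence on parameters. Section~\ref{s:comb} treats comb graphs, and Section~\ref{s:obs} proves the obstruction. Section~\ref{s:disc} discusses what remains open.

\section{Models and main results}\label{s:main}

\subsection{Dynamical systems}

Let $\A=\{1,2,3\}$. For $a\in\A$, define a substitution by $\sigma_a(a)=a$ and $\sigma_a(b)=ab$ for $b\ne a$.

\begin{defn}
Let $s=(s_n)_{n\ge0}$ be a sequence in $\A$ in which every letter occurs infinitely often, called the \emph{directive sequence}. The \emph{tiles of level $n$} are the words $W_b^n=\sigma_{s_0}\cdots\sigma_{s_{n-1}}(b)$, $b\in\A$. The \emph{Arnoux--Rauzy subshift} $\Omega$ consists of all $\omega\in\A^\Z$ whose finite subwords occur in tiles.
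\end{defn}

This subshift is minimal and uniquely ergodic \cite{AR,Bo}. We denote its letter frequencies by $\nu_1,\nu_2,\nu_3$.

A \emph{cyclic block} is a string of four consecutive entries of $s$ of the form $abca$, with $a,b,c$ distinct. Let $J(n)$ be the largest number of disjoint cyclic blocks in $s_0\dots s_{n-1}$. We use two conditions:
\[
\text{(C1)}\quad J(n)\to\infty,\qquad\qquad\text{(C2)}\quad J(n)/\log n\to\infty .
\]
Both hold almost surely for every ergodic measure on directive sequences which gives positive mass to the word $1231$.

\begin{example}
The sequence $s=123123\dots$ satisfies (C2). It gives the Tribonacci subshift, generated by $1\mapsto12$, $2\mapsto13$, $3\mapsto1$.
\end{example}

\subsection{Operators and graphs}

Let $\Omega$ be any minimal, uniquely ergodic subshift. Let $\V_r$ be the finite-dimensional space of real functions on its words of length $r$, the \emph{potentials of range $r$}. For $V\in\V_r$ and $\omega\in\Omega$, put
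\[
(H_\omega u)(j)=(\Delta u)(j)+V(\omega_j\dots\omega_{j+r-1})u(j),\qquad(\Delta u)(j)=u(j+1)+u(j-1).
\]
The IDS $N_V(E)$ is continuous in $(E,V)$ and nondecreasing in $E$. It is locally constant exactly off the spectrum. By the GLT, its values in gaps lie in the group $\SG$ generated by the frequencies of words \cite{DF}.

A label $\ell\in\SG\cap(0,1)$ is \emph{open} if $N_V^{-1}(\ell)$ is a nondegenerate interval. Otherwise this set is a single point $E$, and $\ell$ is \emph{closed at $E$}.

For an Arnoux--Rauzy subshift, $\SG=\Z\nu_1+\Z\nu_2+\Z\nu_3$. Moreover, for $n\ge r-1$ the transfer matrix $T_b^n(E)\in SL(2,\R)$ across a tile $W_b^n$ is independent of the neighbouring tiles. Both facts are proved in Lemma~\ref{l:tiles}.

The \emph{metric comb} $\Gamma_\omega$ is the graph $\Z$ with unit edge lengths, with a dangling edge of length $d_{\omega_j}\ge0$ attached at each vertex $j$. We equip it with the Kirchhoff Laplacian. Its gap labels lie in $\overline L^{-1}\SG\cap[0,\infty)$, where $\overline L=1+\sum_a\nu_ad_a$ \cite{BS,So}.

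\subsection{Statement of main results}

In the first four theorems, $\Omega$ is an Arnoux--Rauzy subshift.

\subsubsection*{Main result 1 -- characterization of closed gaps}

\begin{thm}\label{t:crit}
Assume {\rm(C1)} and let $V\in\V_r$. Some label is closed at $E$ if and only if $T_b^n(E)\to I$ in $PSL(2,\R)$ as $n\to\infty$, for every $b\in\A$.
\end{thm}

\subsubsection*{Main result 2 -- all gaps are open at every coupling}

\begin{thm}\label{t:chiral}
Assume {\rm(C1)} and let $V\in\V_r$. The polynomial
\[
\mathcal C_V(E)=\tr(T_1^nT_2^nT_3^n)-\tr(T_1^nT_3^nT_2^n)
\]
is independent of $n\ge r-1$, and a label can be closed only at one of its real zeros.

In particular, let $\varphi:\A\to\R$ be injective. For the potential $\lambda(\varphi(\omega_j)-\varphi(\omega_{j+1}))$, all labels are open for every $\lambda\ne0$.
\end{thm}

\subsubsection*{Main result 3 -- the standard Hamiltonians}

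For potentials of range one, reflection symmetry makes $\mathcal C_V$ vanish identically, and a further argument is needed.

\begin{thm}\label{t:letter}
Assume {\rm(C2)}.
\begin{enumerate}
\item Let $V:\A\to\R$ be nonconstant. For the potential $\lambda V(\omega_j)$, each label is open for all but finitely many $\lambda\in\R$. Hence all labels are open for all but countably many $\lambda$.
\item For every $r\ge1$, all labels are open for every $V\in\V_r$ outside a meagre set of Lebesgue measure zero.
\end{enumerate}
\end{thm}

\subsubsection*{Main result 4 -- metric combs}

The analogue of the conjecture in \cite{So} holds for Arnoux--Rauzy combs.

\begin{thm}\label{t:comb}
Assume {\rm(C2)}. Let $B\subset\A$ be nonempty, and put $d_a=0$ for $a\notin B$. For all $(d_a)_{a\in B}\in(0,\infty)^B$ outside a meagre set of measure zero, the set of gap labels of the metric comb equals $\overline L^{-1}\SG\cap[0,\infty)$.
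\end{thm}

\subsubsection*{Main result 5 -- a dynamical obstruction}

\begin{thm}\label{t:obs}
Fix $r\ge1$.
\begin{enumerate}
\item Let $1,\alpha,\beta$ be rationally independent, $0<\beta<1$, and let $\Omega$ be generated by the sequences $\chi_{[0,\beta)}(\theta+j\alpha\bmod1)$. There is $C=C(r)$ such that every open label of every $V\in\V_r$ has the form $p+q\alpha+m\beta$, with $p,q,m\in\Z$ and $|m|\le C$.
\item Let $\Omega$ be generated by a primitive substitution $\sigma$ with Perron eigenvalue $\beta$. Suppose that a field embedding $\iota:\Q(\beta)\to\C$ satisfies $\iota(\beta)\ne\beta$ and $|\iota(\beta)|>1$. There is $C=C(r,\sigma)$ such that every open label $\ell$ of every $V\in\V_r$ satisfies $|\iota(\ell)|\le C$.
\end{enumerate}
In both cases, infinitely many labels are closed simultaneously for all $V\in\V_r$.
\end{thm}

Part (2) applies, for instance, to $a\mapsto abbb$, $b\mapsto a$. Finite range matters here, since generic continuous potentials over the same systems have all gaps open \cite{ABD}.

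\subsubsection*{Outline of theorems}

Theorems~\ref{t:crit} and~\ref{t:chiral} are proved in Section~\ref{s:closed}, Theorem~\ref{t:letter} in Section~\ref{s:generic}, and Theorem~\ref{t:comb} in Section~\ref{s:comb}. The proof of Theorem~\ref{t:obs}, in Section~\ref{s:obs}, is independent of these.

\section{Dry Ten Martini Problem -- preliminaries}\label{s:pre}

\subsection{Transfer matrices}

The one-step transfer matrix at a site with potential $v$ is $M(E-v)$, where
\[
M(h)=\begin{pmatrix}h&-1\\1&0\end{pmatrix}.
\]
Let $\Omega^n$ be the Arnoux--Rauzy subshift directed by $(s_j)_{j\ge n}$. The substitution $\sigma_{s_0}\cdots\sigma_{s_{n-1}}$ maps $\Omega^n$ into $\Omega$. So $\Omega$ contains concatenations of tiles of every level.

\begin{lem}\label{l:tiles}
For $n\ge r-1$, the potential on a tile of level $n$ in such a concatenation depends only on the type of the tile. With $a=s_n$,
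\begin{equation}\label{e:T}
T_a^{n+1}=T_a^n,\qquad T_b^{n+1}=T_b^nT_a^n\quad(b\ne a).
\end{equation}
Moreover, $\SG=\Z\nu_1+\Z\nu_2+\Z\nu_3$.
\end{lem}

\begin{proof}
If an infinite word begins with $P$, its image under $\sigma_a$ begins with $\sigma_a(P)a$. By induction, all right-infinite concatenations of level-$n$ tiles share their first $n$ letters. This gives the first claim. Equation \eqref{e:T} follows from $W_a^{n+1}=W_a^n$ and $W_b^{n+1}=W_a^nW_b^n$.

For the same reason, the frequency of a word of length at most $n+1$ is an integer combination of the densities of the three level-$n$ tiles. These densities are integer combinations of the $\nu_a$, because the incidence matrices of the $\sigma_a$ lie in $GL(3,\Z)$.
\end{proof}

\subsection{Lifts and the rotation number}\label{ss:lifts}

Identify the real projective line with $\R/\Z$. Let $\mathcal G$ be the group of lifts to $\R$ of the elements of $PSL(2,\R)$. Its elements are increasing and commute with integer translations. It contains all translations, as lifts of rotations.

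We use the following standard form of oscillation theory \cite{DF,DS}. For a suitable orientation there are lifts $\widetilde M(h)\in\mathcal G$, continuous and nondecreasing in $h$, with three properties.
\begin{enumerate}
\item[(R1)] $|\widetilde M(h)(t)-t|\le C_0$ for all $h,t$. (The image of the direction $(0,1)$ does not depend on $h$.)
\item[(R2)] $\widetilde M(h+\varepsilon)\widetilde M(h'+\varepsilon)(t)>\widetilde M(h)\widetilde M(h')(t)$ for all $h,h',t$ and $\varepsilon>0$.
\item[(R3)] Let $\widetilde M_\omega^{(k)}$ be the composition of the lifts at the sites $0,\dots,k-1$. Then $\widetilde M^{(k)}_\omega(t)/k\to N_V(E)$ for all $\omega$ and $t$.
\end{enumerate}

Fix a label $\ell=\sum_av_a\nu_a$, with $v_a\in\Z$. Compose the lifts across the tile $W_b^n$, and subtract the integer $\sum_av_a|W_b^n|_a$, where $|W|_a$ counts the letter $a$ in $W$. Call the result $A_b^n\in\mathcal G$. With $a=s_n$,
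\begin{equation}\label{e:A}
A_a^{n+1}=A_a^n,\qquad A_b^{n+1}=A_b^nA_a^n\quad(b\ne a).
\end{equation}
By (R3), the composition of these maps along a concatenation of tiles has mean displacement $N_V(E)-\ell$ per site.

\begin{defn}
A sequence of triples $\bA^n=(A_b^n)_{b\in\A}\in\mathcal G^3$, $n\ge m$, is \emph{neutral} if it satisfies \eqref{e:A} and
\[
\min_bA_b^n(t)\le t\le\max_bA_b^n(t)\qquad\text{for all }n\ge m,\ t\in\R.
\]
\end{defn}

We write $\|\bA\|=\max_b\sup_t|A_b(t)-t|$ and $w_n=(2/3)^{J(n)}$. Note that $s_m\dots s_{n-1}$ contains at least $J(n)-J(m)-1$ disjoint cyclic blocks.

\section{Dry Ten Martini Problem -- structure of closed gaps}\label{s:closed}

We first show that neutral sequences converge to the identity. We then show that closed gaps produce neutral sequences.

\subsection{Nested intervals}\label{ss:nested}

Let $(\bA^n)_{n\ge m}$ be neutral. Define $g_n,g_n^b\in\mathcal G$ by $g_m=\mathrm{id}$, $g_m^b=(A_b^m)^{-1}$ and, with $a=s_n$,
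\[
g_{n+1}=g_nA_a^n,\qquad g_{n+1}^a=g_n,\qquad g_{n+1}^b=g_n^b\quad(b\ne a).
\]
By induction and \eqref{e:A},
\begin{equation}\label{e:g}
A_b^n=(g_n^b)^{-1}g_n .
\end{equation}
Let $I_n(t)$ be the convex hull of the three points $g_n^b(t)$. By \eqref{e:g}, neutrality says exactly that $g_n(t)\in I_n(t)$. In passing from $n$ to $n+1$, one of the three points is replaced by $g_n(t)$. Hence
\[
I_{n+1}(t)\subset I_n(t).
\]

Write $g_n^-=g_n^{s_n}$ and $t'=A^n_{s_n}(t)$, and put
\begin{equation}\label{e:delta}
\begin{aligned}
\delta_n^+(t)&=g_{n+1}(t)-g_n(t)=g_n(t')-g_n(t),\\
\delta_n^-(t)&=g_n(t)-g_n^-(t)=g_n^-(t')-g_n^-(t).
\end{aligned}
\end{equation}
Both numbers have the sign of $t'-t$. Each has modulus at least $1$ if and only if $|t'-t|\ge1$.

\begin{lem}\label{l:block}
Suppose that $s_j\dots s_{j+3}$ is a cyclic block, $j\ge m$. For every $t$ there is $n\in\{j,j+1,j+2\}$ such that
\[
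|I_{j+4}(t)|\le|\delta_n^+(t)|,\qquad|\delta_n^+(t)|+|\delta_n^-(t)|\le|I_j(t)|.
\]
\end{lem}

\begin{proof}
The second inequality holds for every $n\ge j$. Indeed, $g_n(t)$ lies between $g_n^-(t)$ and $g_{n+1}(t)$, and both of these belong to $I_j(t)$.

For the first, write $I_{j+4}(t)=[p,q]$. We may assume $p<q$. Call an index $n$ \emph{high} if $g_n(t)\ge q$, and \emph{low} if $g_n(t)\le p$. We must find two consecutive indices among $j,\dots,j+3$, one high and one low. Suppose there are none.

The letters $s_j,s_{j+1},s_{j+2}$ are distinct, so $I_{j+3}(t)$ is the convex hull of $g_j(t)$, $g_{j+1}(t)$, $g_{j+2}(t)$. Since it contains $[p,q]$, one of these three indices is high and one is low. They must be $j$ and $j+2$, and then $j+1$ is neither high nor low. The same argument applied to $I_{j+4}(t)$ shows that $j+1$ and $j+3$ are one high and one low. This is a contradiction.
\end{proof}

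\begin{prop}\label{p:neutral}
Assume {\rm(C1)}, and let $(\bA^n)_{n\ge m}$ be neutral.
\begin{enumerate}
\item If $J(n)>J(m)+2\|\bA^m\|$, then $|I_n(t)|<1$ for all $t$.
\item $\|\bA^n\|\to0$.
\item There are absolute constants $\varepsilon_0,C>0$ such that $\|\bA^m\|<\varepsilon_0$ implies $\|\bA^n\|\le C\|\bA^m\|\,w_n/w_m$ for all $n\ge m$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) In Lemma~\ref{l:block}, if $|I_{j+4}(t)|\ge1$, then $|\delta_n^+(t)|\ge1$, and so $|\delta_n^-(t)|\ge1$. Hence $|I_j(t)|\ge|I_{j+4}(t)|+1$. Since $|I_m(t)|\le2\|\bA^m\|$, the claim follows.

(2) Choose $n_0$ as in (1), and write $I_{n_0}(t)=[p(t),q(t)]$. The functions $p,q$ are uniformly continuous, and $q-p\le1-\varepsilon$ for some $\varepsilon>0$. All $g_n$ with $n\ge n_0$ lie between $p$ and $q$. So there is $\eta>0$ such that these maps send intervals of length $\eta$ to intervals of length at most $1-\varepsilon/2$.

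A matrix of large norm sends some short arc onto almost the whole projective line. The matrices underlying the $g_n$ are therefore bounded. Thus the derivatives of all $g_n$ and $g_n^b$ lie in $[K^{-1},K]$ for some $K$. By \eqref{e:delta}, $|\delta_n^-|\ge K^{-2}|\delta_n^+|$. For each cyclic block, Lemma~\ref{l:block} now gives
\begin{equation}\label{e:contract}
|I_{j+4}(t)|\le(1+K^{-2})^{-1}|I_j(t)|.
\end{equation}
By \eqref{e:g}, $\|\bA^n\|\le K\sup_t|I_n(t)|\to0$.

(3) All the maps $g_n,g_n^b$ are uniformly within $\|\bA^m\|$ of the identity. In $\mathcal G$, uniform closeness to the identity implies $C^1$ closeness. For small $\varepsilon_0$ we may therefore take $K^2=2$ in \eqref{e:contract}.
\end{proof}

\subsection{Proof of Theorem~\ref{t:crit}}

\begin{prop}\label{p:equiv}
Assume {\rm(C1)}. For $\ell=\sum_av_a\nu_a$ and $(E,V)\in\R\times\V_r$, the following are equivalent.
\begin{enumerate}
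\item $\ell\in(0,1)$, and $\ell$ is closed at $E$.
\item Every neighbourhood of $(E,V)$ contains points where $N>\ell$ and points where $N<\ell$.
\item The sequence $(\bA^n)_{n\ge r-1}$ is neutral.
\item $\|\bA^n\|\to0$.
\end{enumerate}
\end{prop}

\begin{proof}
Clearly (1) implies (2).

Suppose that $A_b^n(t)<t$ for some $n,t$ and all $b$. This persists in a neighbourhood of $(E,V)$. There, every composition of the three maps sends $t$ into $(-\infty,t]$, so $N\le\ell$. The reverse inequalities give $N\ge\ell$ in the same way. Thus (2) implies (3).

By Proposition~\ref{p:neutral}, (3) implies (4).

Assume (4), and let $\varepsilon>0$. Apply (R2) at the last two sites of a tile, and monotonicity at the other sites. We get $\delta>0$ such that, for all large $n$, raising $E$ to $E+\varepsilon$ raises every $A_b^n(t)$ by at least $\delta$. For large $n$, the three maps at $E+\varepsilon$ thus move every point to the right by at least $\delta/2$. Hence $N_V(E+\varepsilon)>\ell$. Similarly $N_V(E-\varepsilon)<\ell$, and (1) follows by continuity.
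\end{proof}

This proves the ``only if'' part of Theorem~\ref{t:crit}. Conversely, suppose that $T_b^n(E)\to I$ in $PSL(2,\R)$. For large $n$, the lifts closest to the identity satisfy \eqref{e:A}. At one fixed large level, they differ from the composed lifts $\widetilde M$ by three integers. The matrix $(|W_b^n|_a)$ lies in $GL(3,\Z)$, so these lifts are the maps $A_b^n$ for some $v\in\Z^3$. Proposition~\ref{p:equiv} applies. \qed

\subsection{Proof of Theorem~\ref{t:chiral}}

Let $A,B,C\in SL(2,\R)$. Using $A^2=(\tr A)A-I$ and cyclicity of the trace,
\[
\tr(A\cdot BA\cdot CA)-\tr(A\cdot CA\cdot BA)=\tr(ABC)-\tr(ACB).
\]
So $\mathcal C_V$ is preserved by \eqref{e:T} when $s_n=1$. The other two cases follow by permuting the letters cyclically. At a closed gap, let $n\to\infty$. Theorem~\ref{t:crit} gives $\mathcal C_V(E)=0$.

For the second statement, relabel the letters so that $s_0=1$, and put $e_b=\lambda(\varphi(b)-\varphi(1))$. The tiles of level one are $1$, $12$, $13$, and each is followed by the letter $1$. Hence
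\[
T_1^1=M(E),\qquad T_b^1=M(E-e_b)M(E+e_b)\quad(b=2,3).
\]
The quantity $\tr(ABC)-\tr(ACB)$ is the determinant with rows $(X_{11}-X_{22},X_{12},X_{21})$, $X=A,B,C$. Therefore
\[
\mathcal C_V(E)=\det\begin{pmatrix}E&-1&1\\E^2-e_2^2&e_2-E&E+e_2\\E^2-e_3^2&e_3-E&E+e_3\end{pmatrix}=2e_2e_3(e_3-e_2).
\]
This is a nonzero constant, so no label is closed. \qed

\section{Dry Ten Martini Problem -- dependence on parameters}\label{s:generic}

Throughout this section we assume (C2), so that $\sum_nnw_n<\infty$. Fix a label $\ell$. Let $\mathcal Z\subset\R\times\V_r$ be the set of $(E,V)$ such that $\ell$ is closed at $E$. We show that $\mathcal Z$ is analytic, and then that $\ell$ is open at large coupling.

\subsection{Analyticity}

\begin{lem}\label{l:analytic}
Near each of its points, $\mathcal Z$ is the zero set of a real-analytic map.
\end{lem}

\begin{proof}
We construct the stable manifold of the identity for \eqref{e:A}, by the Lyapunov--Perron method.

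\emph{Step 1: linearization.} Near the identity write $A_b=\exp X_b$, with $X_b\in\mathfrak{sl}_2$. The norm $|X|=\max_b|X_b|$ is comparable to $\|\bA\|$. Equation \eqref{e:A} becomes
\[
X^{n+1}=L_nX^n+Q_n(X^n),
\]
where, for $a=s_n$, $(L_nX)_a=X_a$ and $(L_nX)_b=X_a+X_b$ for $b\ne a$. Each $Q_n$ is one of three holomorphic maps which vanish to second order at $0$.

Let $\phi_n(X)$ be the average of the $X_b$ with respect to the letter frequencies of $\Omega^n$. Counting letters in $\sigma_{s_n}(\Omega^{n+1})$ gives $\phi_{n+1}\circ L_n=\kappa_n\phi_n$, with $1\le\kappa_n\le2$.

Suppose that $X\in\R^3$ and $\phi_m(X)=0$. Then the translations by the entries of $L_{n-1}\cdots L_mX$ form a neutral sequence, since these entries have average zero. Proposition~\ref{p:neutral}(3) and scaling give
\begin{equation}\label{e:stable}
|L_{n-1}\cdots L_mX|\le C\,\frac{w_n}{w_m}\,|X|\qquad(X\in\ker\phi_m).
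\end{equation}
The same holds for matrix-valued $X$, entry by entry.

\emph{Step 2: the inhomogeneous equation.} Fix $m$. For $i=1,2$, let $\mathcal B_i$ be the Banach space of sequences $(X^n)_{n\ge m}$ in $\mathfrak{sl}_2(\C)^3$ with norm $\sup_n|X^n|/w_n^i$. For $Z\in\ker\phi_m$, put $\mathcal SZ=(L_{n-1}\cdots L_mZ)_n$. By \eqref{e:stable}, $\|\mathcal SZ\|_{\mathcal B_1}\le C|Z|/w_m$.

Let $\one=(1,1,1)$. Given $Y\in\mathcal B_2$, define
\[
p_n=-\sum_{j\ge n}\frac{\phi_{j+1}(Y^j)}{\kappa_n\cdots\kappa_j},\qquad
Z^m=0,\quad Z^{n+1}=L_nZ^n+\bigl(Y^n+p_nL_n\one-p_{n+1}\one\bigr).
\]
The term in parentheses lies in $\ker\phi_{n+1}$. Like $p_n$, it has norm at most $C\|Y\|\sum_{j\ge n}w_j^2$. The sequence $\mathcal KY=(p_n\one+Z^n)_n$ solves $X^{n+1}=L_nX^n+Y^n$, and \eqref{e:stable} gives
\[
\|\mathcal K\|_{\mathcal B_2\to\mathcal B_1}\le C\sum_{j\ge m}(j+1)w_j .
\]
This bound tends to zero as $m\to\infty$.

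Every solution $X\in\mathcal B_1$ equals $\mathcal SZ+\mathcal KY$, with $Z=X^m-\phi_m(X^m)\one$. Indeed, since $\kappa_n\ge1$, a homogeneous solution which tends to zero starts in $\ker\phi_m$.

\emph{Step 3: the nonlinear equation.} Fix a point of $\mathcal Z$. By Propositions~\ref{p:neutral} and~\ref{p:equiv}, its sequence satisfies $|X^n|\le Rw_n$ for some $R>0$ and all large $n$. Take $R'$ to be a large multiple of $R$, and then take $m$ large. For $|Z|<5Rw_m$, the map
\[
X\mapsto\mathcal SZ+\mathcal K\bigl((Q_n(X^n))_n\bigr)
\]
is a contraction of the ball of radius $R'$ in $\mathcal B_1$. Its fixed point $X[Z]$ is holomorphic in $Z$.

For $(E,V)$ near the given point, $X^m=X^m(E,V)$ is analytic and $|X^m|<2Rw_m$. Consider the analytic equation
\begin{equation}\label{e:mfd}
X^m=X\bigl[X^m-\phi_m(X^m)\one\bigr]^m .
\end{equation}
If \eqref{e:mfd} holds, then $\|\bA^n\|\to0$, and so $(E,V)\in\mathcal Z$. Conversely, let $(E,V)\in\mathcal Z$. By Proposition~\ref{p:neutral}(3), its sequence lies in the ball of radius $R'$. By Step 2 it is the fixed point, so \eqref{e:mfd} holds.
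\end{proof}

\begin{cor}\label{c:line}
The set of $V\in\V_r$ for which $\ell$ is closed is a closed set. It meets every affine line in a discrete set or contains the whole line.
\end{cor}

\begin{proof}
If $\|V-V'\|_\infty\le\varepsilon$, then $N_V(E-\varepsilon)\le N_{V'}(E)\le N_V(E+\varepsilon)$. So an open label stays open under small perturbations. Also, the energy at which $\ell$ is closed depends continuously on $V$.

Parametrize the line by $\lambda$. Let $\Lambda$ be the set of accumulation points of the parameters at which $\ell$ is closed. This set is closed. If $\lambda_0\in\Lambda$, the corresponding point $(E_0,\lambda_0)$ is a non-isolated point of a real-analytic subset of the plane. By the Puiseux parametrization, that subset contains a simple arc with $(E_0,\lambda_0)$ in its interior. Each $\lambda$ has at most one corresponding $E$. So $\lambda$ is injective along the arc, and takes all values near $\lambda_0$. Hence $\Lambda$ is also open, and is either empty or $\R$.
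\end{proof}

\subsection{Large coupling}

\begin{prop}\label{p:large}
Let $V:\A\to\R$ be nonconstant. The label $\ell$ is open for $\lambda V$ when $|\lambda|$ is large enough.
\end{prop}

\begin{proof}
Replacing $V$ by $-V$ if necessary, suppose that $\ell$ is closed along a sequence $\lambda\to+\infty$, at energies $E=O(\lambda)$. All limits below are along this sequence, and we pass to subsequences freely. Implied constants may depend on the levels, but not on $\lambda$.

Use the notation of Subsection~\ref{ss:nested}, starting at level $0$. By (R1) and Proposition~\ref{p:neutral}(1), there is $n_0$ independent of $\lambda$ such that $|I_{n_0}(t)|<1$ for all $t$.

\emph{Step 1: reflections.} Let $\rho$ be a lift of $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. The product of $M(h)$ with this matrix is an involution of determinant $-1$. Any lift of such an involution is a decreasing involution of $\R$. Put $R_n=\rho g_n$ and $R_n^b=\rho g_n^b$. These are decreasing involutions for $n=0$. Since
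\[
R_{n+1}=R_nR_n^{s_n}R_n ,
\]
they are so for all $n$. Also $A_b^n=R_n^bR_n$.

For each such involution $R$, define $x<y<x+1$ by $R(x)=x$ and $R(y)=y-1$. Write $x_n,y_n,x_n^b,y_n^b$ accordingly. For every $t$, the point $R_n(t)$ lies in the convex hull of the $R_n^b(t)$. Hence $x_n$ lies in the convex hull of the $x_n^b$, and likewise for $y_n$.

For all $b,b'$ we have $x_{n_0}^{b'}<y_{n_0}^b<x_{n_0}^{b'}+1$. Otherwise $|R_{n_0}^b(t)-R_{n_0}^{b'}(t)|\ge1$ at $t=y_{n_0}^b$, contrary to the choice of $n_0$. So the points $x_n$ and $y_n$, $n\ge n_0$, lie in two disjoint arcs of the projective line. After a conjugation depending on $\lambda$, we have $x_n<0<y_n$ in an affine coordinate.

Represent $R_n$ by the matrix with eigenvalue $1$ at $y_n$ and $-1$ at $x_n$:
\[
P_n=\begin{pmatrix}c_n&p_n\\q_n&-c_n\end{pmatrix},\qquad c_n^2+p_nq_n=1,\qquad p_n,q_n>0,\qquad x_n=\frac{c_n-1}{q_n}.
\]
Let $\pi(n)$ be the last index $j<n$ with $s_j=s_n$. From now on, take $n$ so large that $\pi(n)\ge n_0$. Then $P_{n+1}=P_nP_{\pi(n)}P_n$, that is,
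\begin{equation}\label{e:P}
P_{n+1}+P_{\pi(n)}=\tau_nP_n,\qquad\tau_n=\tr(P_nP_{\pi(n)}).
\end{equation}

\emph{Step 2: slow growth at some level.} We claim that there is a fixed $m$ such that, after a diagonal conjugation, the matrices of $R_m$ and of the three $R_m^b$ are $O(\lambda^{1/12})$. We may assume that $p_nq_n$ converges for each $n$.

Suppose first that $p_nq_n\to0$ for some $n$ from which on \eqref{e:P} holds. Then $|c_n|\to1$, so $\tau_n=O(1)$ by the diagonal entries of \eqref{e:P}. The off-diagonal entries give $p_{n+1}=O(p_n)$ and $q_{n+1}=O(q_n)$. By induction, $p_j=O(p_n)$ and $q_j=O(q_n)$ for each $j\ge n$. Conjugate so that $p_n=q_n$. Then each $P_j$ with $j\ge n$ is bounded, and the claim follows.

Otherwise $q_n\asymp1/p_n$ and $|x_n|\asymp p_n$ for each large $n$. Up to sign,
\[
\tr(P_iP_j)=2c_ic_j+p_iq_j+p_jq_i
\]
is the trace of a fixed word in the matrices $M(E-\lambda V(a))^{\pm1}$. So $p_i/p_j$ is bounded by a power of $\lambda$. After a diagonal conjugation, we may assume that the finite limits $\xi_n=\lim\log p_n/\log\lambda$ exist.

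Dividing the two off-diagonal entries of \eqref{e:P} gives $p_{n+1}p_{\pi(n)}\asymp p_n^2$ for large $n$. Hence $\xi_{n+1}+\xi_{\pi(n)}=2\xi_n$. Let $\xi_n^b$ be the limit corresponding to $R_n^b$. The convex hull property of $x_n$ passes to $\xi_n$. So the translations by $\xi_n-\xi_n^b$ form a neutral sequence. By Proposition~\ref{p:neutral} they tend to zero, which again gives the claim.

Consequently, the seven traces
\begin{equation}\label{e:seven}
\tr T_a^m,\qquad\tr(T_a^mT_b^m)\quad(a<b),\qquad\tr(T_1^mT_2^mT_3^m)
\end{equation}
are $O(\lambda^{1/2})$ at the energy $E$.

\emph{Step 3: the order of growth is an integer.} Each trace in \eqref{e:seven} is the discriminant of a periodic Schr\"odinger operator. As a polynomial in the energy, it is therefore the characteristic polynomial of a Hermitian Floquet matrix, with phase $\pi/2$, which is affine in $\lambda$. By Rellich's theorem \cite[Section II.6]{Ka}, each root is a convergent Laurent series in $1/\lambda$ with at most a simple pole.

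Among the roots of all seven polynomials, let $E^\circ$ be one closest to $E$. Along a subsequence, it belongs to a single branch $E^\circ(\lambda)$. Every root $e$ satisfies $|E^\circ-e|\le2|E-e|$. So the traces \eqref{e:seven} are also $O(\lambda^{1/2})$ at $E^\circ(\lambda)$. Along this branch they are meromorphic at $\lambda=\infty$, and hence bounded.

The trace of any word in three elements of $SL(2,\C)$ is a polynomial in their seven traces \eqref{e:seven} \cite{Ho}. Since \eqref{e:T} is invertible, each $T_a^0$ is a word in the $T_b^m$ and their inverses. Thus $\tr T_a^0=E^\circ(\lambda)-\lambda V(a)$ is bounded for every $a$. This is impossible, as $V$ is nonconstant.
\end{proof}

\subsection{Proof of Theorem~\ref{t:letter}}

By Proposition~\ref{p:large}, the set of $\lambda$ at which $\ell$ is closed is bounded. By Corollary~\ref{c:line} it is closed and discrete, and hence finite. There are countably many labels, so (1) follows.

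For (2), use (1) to choose $V_*\in\V_1\subset\V_r$ for which $\ell$ is open. The potentials for which $\ell$ is closed form a closed set, which meets each line through $V_*$ in a discrete set. In polar coordinates about $V_*$, we see that this set has measure zero. It is therefore nowhere dense. Take the union over all labels. \qed

\section{Detailed example -- Arnoux--Rauzy comb graphs}\label{s:comb}

\subsection{Reduction to an effective potential}

For $h\in\R^3$, write $n(h)=N_{-h}(0)$ for the density of negative eigenvalues of $\Delta-h(\omega_j)$. Call $k>0$ \emph{regular} if $\sin k\ne0$ and $\cos(kd_a)\ne0$ for all $a$. For such $k$, put
\[
h_a(k)=2\cos k-\sin k\,\tan(kd_a).
\]

Consider the quadratic form $\int(|u'|^2-k^2|u|^2)$ on a finite piece of the comb. Its domain is the direct sum, orthogonal for the form, of two subspaces. The first consists of the functions which vanish on $\Z$. The second consists of the solutions of $-u''=k^2u$ away from $\Z$, and on it the form equals $\frac{k}{\sin k}\langle u,(h-\Delta)u\rangle$, up to boundary terms.

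Let $\mathcal N(k)$ be $\overline L$ times the IDS at $k^2$. Counting negative directions gives
\begin{equation}\label{e:comb}
\mathcal N(k)=\Bigl\lfloor\frac k\pi\Bigr\rfloor+\sum_a\nu_a\Bigl\lfloor\frac{kd_a}\pi+\frac12\Bigr\rfloor+
\begin{cases}1-n(h(k)),&\sin k>0,\\ n(h(k)),&\sin k<0.\end{cases}
\end{equation}

\subsection{Proof of Theorem~\ref{t:comb}}

The function $\mathcal N$ is nondecreasing, from $0$ to $\infty$. We show that for generic lengths it is continuous, and constant on at least one side of every $k$ with $\mathcal N(k)\in\SG$. This proves the theorem. Each set of lengths excluded below is contained in a countable union of compact null sets, and so is also meagre.

\emph{Regular points.} Here $\mathcal N$ is continuous by \eqref{e:comb}. Suppose that $\mathcal N(k)\in\SG$ and that $\mathcal N$ is constant on neither side of $k$. Then $\ell=n(h(k))\in\SG$, and condition (2) of Proposition~\ref{p:equiv} holds. So $h(k)$ belongs to the set $Z_\ell\subset\R^3$ of those $h$ for which the potential $-h$ has $\ell$ closed at $0$.

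By Lemma~\ref{l:analytic}, $Z_\ell$ is a countable union of analytic submanifolds. Projection along $\one$ is injective on $Z_\ell$, and its image is null by Theorem~\ref{t:letter}(2). By invariance of domain, these submanifolds have dimension at most one. By Theorem~\ref{t:letter}(1), $Z_\ell$ meets each plane containing $\R\one$ in a finite set.

Let $P_B$ be the span of $\one$ and of the coordinate vectors indexed by $B$. We have just seen that $Z_\ell\cap P_B$ has codimension at least two in $P_B$. At regular points, the map $(k,(d_a)_{a\in B})\mapsto h\in P_B$ is a submersion, since $\partial h_a/\partial d_a\ne0$ and $(2\cos k)'\ne0$. The preimage of $Z_\ell$ therefore has codimension at least two. It projects to a null set of lengths, which we exclude for every $\ell$.

\emph{Points with $\cos(kd_a)=0$.} We require that at each such point $\sin k\ne0$, that $\cos(kd_b)\ne0$ for $b\ne a$, and that $\Delta-h(k)$ is invertible on each of the finitely many subwords lying between consecutive letters $a$. The last requirement fails only at eigenvalues of finitely many compact graphs which do not involve $d_a$. So, with the other lengths fixed, only countably many $d_a$ are excluded.

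Near such a point $|h_a|$ is large. By a Schur complement, the negative index of the form is the index on these subwords, which is constant, plus the contribution of the sites with letter $a$. That contribution has density $\nu_a$ before the point and $0$ after it. This cancels the jump of the floor function in \eqref{e:comb}. Thus $\mathcal N$ is locally constant.

\emph{The points $k=m\pi$.} For $k=m\pi+\delta$ we have
\[
(-1)^mh_a(k)=2-\delta\tan(m\pi d_a)+O(\delta^2).
\]
Since $n(2\cdot\one)=1$ and $n(-2\cdot\one)=0$, \eqref{e:comb} shows that $\mathcal N$ is continuous at $m\pi$. We require $\tau=\sum_a\nu_a\tan(m\pi d_a)\ne0$, and take $\delta$ small with $\delta\tau<0$.

Divide $\Z$ into intervals of a fixed length, so large that the average of $\tan(m\pi d_{\omega_j})$ on each is within $|\tau|/2$ of $\tau$. This is possible by unique ergodicity. The operator $2-\Delta$ dominates the direct sum of the Neumann Laplacians on these intervals. First-order perturbation of their ground states gives $(-1)^mh-\Delta>0$. As $\Delta$ and $-\Delta$ are conjugate by a diagonal unitary, $n(h)$ equals $1$ for even $m$ and $0$ for odd $m$. So $\mathcal N$ is constant on this side of $m\pi$. \qed

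\section{Gap labelling -- labels which are never attained}\label{s:obs}

\subsection{A uniform bound on gap labels}

The usual proof of the GLT writes a label as the mean of a continuous integer-valued function. We observe that this function obeys a bound which is the same for all gaps. The bound is in the spirit of the Milnor--Wood inequality.

Let $\Omega$ be minimal and uniquely ergodic, with shift $S$ and invariant measure $\mu$. For a function $F$ on $\Omega$, write $F_n=\sum_{j=0}^{n-1}F\circ S^j$.

\begin{lem}\label{l:bowen}
There is $C_r$ with the following property. If $\ell$ is an open label of some $V\in\V_r$, then $\ell=\int F\,d\mu$ for a continuous $F:\Omega\to\Z$ such that $|F|\le C_r$ and
\[
|F_n(\omega)-F_n(\omega')|\le C_r\qquad\text{whenever }\omega_j=\omega'_j\text{ for }0\le j<n.
\]
\end{lem}

\begin{proof}
Take $E$ in the gap. By Johnson's theorem \cite{DF}, the transfer matrices are uniformly hyperbolic, so they have a continuous invariant direction. Since $\Omega$ is totally disconnected, this direction has a continuous lift $e:\Omega\to[-1,1]$. Put
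\[
F(\omega)=\widetilde M^{(1)}_\omega(e(\omega))-e(S\omega)\in\Z.
\]
Then $F_n(\omega)=\widetilde M^{(n)}_\omega(e(\omega))-e(S^n\omega)$, which is within $2$ of $\widetilde M^{(n)}_\omega(0)$. By (R3), $\int F\,d\mu=\ell$. If $\omega$ and $\omega'$ agree on $[0,n)$, the two compositions differ only in their last $r-1$ factors. The bounds follow from (R1).
\end{proof}

\subsection{Proof of Theorem~\ref{t:obs}}

(1) The function $F$ depends on finitely many coordinates. It is thus a step function of $\theta$, with jumps in $\Z\alpha$ and $\beta+\Z\alpha$ modulo $1$. Let $-m$ be the sum of its jumps on the second orbit. Summation by parts gives $\ell\in m\beta+\Z+\Z\alpha$.

Let $\omega^\pm$ be the limits of the codings as $\theta\to\beta^\pm$. They differ only at the site $0$. For large $n$,
\[
-m=\sum_{|j|\le n}\bigl(F(S^j\omega^+)-F(S^j\omega^-)\bigr).
\]
Split the sum into $j<0$, $j=0$ and $j>0$. Lemma~\ref{l:bowen} gives $|m|\le4C_r$. Since $\beta$ is a letter frequency, the fractional parts $\{m\beta\}$ are labels. They are closed for all $|m|>4C_r$.

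(2) Let $\mathsf M_{ab}=|\sigma(a)|_b$. The row vector $\nu$ of letter frequencies has entries in $\Q(\beta)$, and $\nu\mathsf M=\beta\nu$. For each letter $a$, choose $\omega^a\in\Omega$ with $\omega^a_0=a$. Define integer vectors by
\[
x_n(a)=F_{|\sigma^n(a)|}(\sigma^n\omega^a),\qquad e_n=x_{n+1}-\mathsf Mx_n .
\]
Split $\sigma^{n+1}(a)$ into words $\sigma^n(b)$. Lemma~\ref{l:bowen} then bounds $x_0$ and all $e_n$ in terms of $r$ and $\sigma$.

Suppose that $F$ depends only on the coordinates in $[-R,R]$. For large $n$, the vector $e_n$ is determined by the first and last $2R$ letters of the words $\sigma^n(b)$. These take finitely many values, and determine their own values at level $n+1$. Hence $(e_n)$ is eventually periodic. By unique ergodicity,
\[
\ell=\lim_{n\to\infty}\beta^{-n}\,\nu\cdot x_n=\nu\cdot x_0+\sum_{n\ge0}\beta^{-n-1}\,\nu\cdot e_n .
\]
The right side is a finite combination of geometric series, which converge at $\iota(\beta)$ as well. Therefore
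\[
\iota(\ell)=\iota(\nu)\cdot x_0+\sum_{n\ge0}\iota(\beta)^{-n-1}\,\iota(\nu)\cdot e_n ,
\]
and this is bounded in terms of $r$ and $\sigma$.

Finally, $\iota(\nu_a)\ne\nu_a$ for some $a$, since $\iota(\nu)$ is an eigenvector for $\iota(\beta)\ne\beta$. The labels $\{m\nu_a\}$ have conjugates $\{m\nu_a\}+m(\iota(\nu_a)-\nu_a)$. They are therefore closed for all large $|m|$. \qed

\medskip

The series for $\iota(\ell)$ is related to the additional traces which Schmieding and Trevi\~no \cite{ST} associate with expanding eigenvalues of a substitution. See \cite{Ke} for the relation between gap labels and Bragg peaks, and \cite{DEF} for the labels attained over full shifts.

\section{Discussion and further remarks}\label{s:disc}

\subsection*{Exceptional couplings}

Theorem~\ref{t:letter} leaves a countable set of couplings undecided. We do not know whether this set contains nonzero couplings for a given $V$. In contrast with the Sturmian case, the periodic approximants can have closed gaps. The periodic word $1213$ has one whenever $V(2)+V(3)=2V(1)$. We therefore expect that exceptional couplings do occur.

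\subsection*{Other directive sequences}

Condition (C1) enters only through Lemma~\ref{l:block}. Without it the intervals $I_n(t)$ are still nested, but we have not shown that they shrink. The substitutive sequence $s=12131213\dots$ is a first case not covered. The proof of that lemma also uses that there are only three letters, so larger alphabets remain open.

\subsection*{Between the two regimes}

For primitive substitutions, Theorem~\ref{t:obs} shows that a potential of finite range can have all gaps open only if no other conjugate of the Perron eigenvalue lies outside the closed unit disc. Theorems~\ref{t:chiral} and~\ref{t:letter} show that this does happen for the cubic Pisot number of the Tribonacci substitution. It would be interesting to decide for which Pisot substitutions the criterion of Theorem~\ref{t:crit} holds.

\begin{thebibliography}{99}

\bibitem{AR} P.~Arnoux and G.~Rauzy, Repr\'esentation g\'eom\'etrique de suites de complexit\'e $2n+1$, \emph{Bull. Soc. Math. France} 119 (1991).

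\bibitem{ABD} A.~Avila, J.~Bochi and D.~Damanik, Opening gaps in the spectrum of strictly ergodic Schr\"odinger operators, \emph{J. Eur. Math. Soc.} 14 (2012).

\bibitem{AD} A.~Avila and V.~Delecroix, Some monoids of Pisot matrices, arXiv:1506.03692.

\bibitem{AYZ} A.~Avila, J.~You and Q.~Zhou, Dry Ten Martini Problem in the non-critical case, arXiv:2306.16254.

\bibitem{BBL} R.~Band, S.~Beckus and R.~Loewy, The dry ten Martini problem for Sturmian Hamiltonians, arXiv:2402.16703.

\bibitem{BS} R.~Band and G.~Sofer, Johnson--Schwartzman gap labelling for metric and discrete decorated graphs, arXiv:2604.08496.

\bibitem{BBG91} J.~Bellissard, A.~Bovier and J.-M.~Ghez, Spectral properties of a tight binding Hamiltonian with period doubling potential, \emph{Comm. Math. Phys.} 135 (1991).

\bibitem{BBG92} J.~Bellissard, A.~Bovier and J.-M.~Ghez, Gap labelling theorems for one dimensional discrete Schr\"odinger operators, \emph{Rev. Math. Phys.} 4 (1992).

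\bibitem{BJ} K.~Bjerkl\"ov and T.~J\"ager, Rotation numbers for quasiperiodically forced circle maps -- mode-locking vs.\ strict monotonicity, \emph{J. Amer. Math. Soc.} 22 (2009).

\bibitem{Bo} M.~Boshernitzan, A unique ergodicity of minimal symbolic flows with linear block growth, \emph{J. Analyse Math.} 44 (1984/85).

\bibitem{DEF} D.~Damanik, \'I.~Emilsd\'ottir and J.~Fillman, Gap labels and asymptotic gap opening for full shifts, arXiv:2412.13391.

\bibitem{DF} D.~Damanik and J.~Fillman, \emph{One-Dimensional Ergodic Schr\"odinger Operators, I. General Theory}, Amer. Math. Soc., 2022.

\bibitem{DGY} D.~Damanik, A.~Gorodetski and W.~Yessen, The Fibonacci Hamiltonian, \emph{Invent. Math.} 206 (2016).

\bibitem{DL} D.~Damanik and D.~Lenz, Zero-measure Cantor spectrum for Schr\"odinger operators with low-complexity potentials, \emph{J. Math. Pures Appl.} 85 (2006).

\bibitem{DHS} V.~Delecroix, T.~Hejda and W.~Steiner, Balancedness of Arnoux--Rauzy and Brun words, in \emph{Combinatorics on Words}, Lecture Notes in Comput. Sci. 8079, Springer, 2013.

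\bibitem{DS} F.~Delyon and B.~Souillard, The rotation number for finite difference operators and its properties, \emph{Comm. Math. Phys.} 89 (1983).

\bibitem{Ge} L.~Ge, The Dry Ten Martini Problem for subcritical Type I operators, arXiv:2609.37438.

\bibitem{Ho} R.~Horowitz, Characters of free groups represented in the two-dimensional special linear group, \emph{Comm. Pure Appl. Math.} 25 (1972).

\bibitem{Ka} T.~Kato, \emph{Perturbation Theory for Linear Operators}, second edition, Springer, 1976.

\bibitem{Ke} J.~Kellendonk, Bragg spectrum, K-theory and gap labelling of aperiodic solids, arXiv:2107.00737.

\bibitem{LXZ} X.~Li, D.~Xu and Q.~Zhou, Monotonicity, global symplectification and the stability of Dry Ten Martini Problem, arXiv:2601.02222.

\bibitem{PS} J.~Puig and C.~Sim\'o, Analytic families of reducible linear quasi-periodic differential equations, \emph{Ergodic Theory Dynam. Systems} 26 (2006).

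\bibitem{Ra} G.~Rauzy, Nombres alg\'ebriques et substitutions, \emph{Bull. Soc. Math. France} 110 (1982).

\bibitem{Ray} L.~Raymond, A constructive gap labelling for the discrete Schr\"odinger operator on a quasiperiodic chain, preprint, 1995.

\bibitem{ST} S.~Schmieding and R.~Trevi\~no, Traces of random operators associated with self-affine Delone sets and Shubin's formula, \emph{Ann. Henri Poincar\'e} 19 (2018).

\bibitem{So} G.~Sofer, Spectral properties of aperiodic metric and discrete graphs, Ph.D. thesis, Technion, 2026, arXiv:2608.27725.

\end{thebibliography}

\end{document}
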